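\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\hF}{\widehat F}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pf}{\par\noindent\textbf{Proof.} }
\newcommand{\done}{\hfill\qed\medskip}

\title{On Higher-Order Cheeger Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the dependence on $k$ in the higher-order Cheeger
inequality: a weighted graph contains $k$ disjoint sets of conductance
at most $C\sqrt{\lambda_k(1+\log k)}$. More generally, every symmetric
Markov generator admits $k$ disjointly supported functions with Rayleigh
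quotients at most $C\lambda_k\log(2+d)$, where $d$ is the smaller of $k$
and the number of further eigenvalues below $C\lambda_k$. In particular,
a ratio $\lambda_{k+1}/\lambda_k$ exceeding an absolute constant forces
exactly $k$ clusters, with no loss depending on $k$. The tools are a
greedy selection of sets, a lower bound for Riesz means derived from the
Bethe sum rule, and the heat semigroup. We obtain consequences for
manifolds and Schr\"odinger operators
(cf.\ Corollaries \ref{cor-gap}--\ref{cor-schr}), show that the
logarithm is necessary, and conjecture a further refinement.
\end{abstract}

\maketitle

\tableofcontents

\section{Disjoint Sets, Spectral Gaps, and Counting Functions}

In \cite{HH} Harrell and Hermi bounded Riesz means of eigenvalues from
below by multiplying an eigenfunction by a plane wave, computing the
energy of the product with the Bethe sum rule, and averaging over the
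wave vector. (See also \cite{HS}, \cite{Lap}.) The Laplace transform
then carried the bound over to the partition function. The lesson is
that, in Euclidean space, low eigenvalues force the presence of more
eigenvalues not far above them. Here we apply this idea in spaces that
have no coordinates, building the plane waves out of the eigenfunctions
themselves. The argument may then fail to produce new eigenvalues, but
when it fails, it exhibits a nearly disconnected piece of the space.
Together with a procedure for counting such pieces exactly, this gives
the optimal form of the higher-order Cheeger inequality.

Our general setting is a finite measure space $(X,\mu)$ with a
\emph{symmetric Markov generator} $L$. This means that $L\ge0$ is
self-adjoint on real $L^2(\mu)$, that $e^{-tL}$ preserves positivity,
and that $e^{-tL}1=1$. We write $\E$ for the quadratic form of $L$ and
\[
0=\lambda_1\le\lambda_2\le\cdots
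\]
for its min-max values, which are the eigenvalues when the spectrum is
discrete. The index $k$ never exceeds $\dim L^2(\mu)$. We need the
counting function beyond the $k$th eigenvalue,
\[
N_k(z)=\#\{j>k:\lambda_j\le z\},
\]
and the quantity
\[
\Lambda_k=\inf\ \max_{1\le i\le k}\frac{\E(g_i)}{\|g_i\|^2},
\]
where the infimum runs over nonzero functions $g_1,\dots,g_k\ge0$ in the
form domain with $g_ig_j=0$ for $i\ne j$. For the Laplacian this is the
energy of a spectral minimal partition \cite{HHT}. Such functions satisfy
$\E(g_i,g_j)=-\lim_{t\to0}t^{-1}\langle g_i,e^{-tL}g_j\rangle\le0$
for $i\neq j$. Since $\E(\sum|a_i|g_i)\ge0$, it follows that
\begin{equation}\label{span}
\E\Big(\sum a_ig_i\Big)\le2\sum a_i^2\,\E(g_i),
\end{equation}
and hence $\lambda_k\le2\Lambda_k$. The problem is to reverse this bound.

The basic example is a \emph{graph}, by which we mean a finite set $V$
with weights $\mu(x)>0$ and $w(x,y)=w(y,x)\ge0$ such that
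$\sum_yw(x,y)\le\mu(x)$. Its form is
\[
\E(f)=\frac12\sum_{x,y}w(x,y)\,|f(x)-f(y)|^2 .
\]
When $\mu$ is the degree, $L$ is the normalized Laplacian. Put
$w(A,B)=\sum_{x\in A,y\in B}w(x,y)$ and $\partial A=w(A,V\setminus A)$.
The \emph{conductance} of a nonempty set and the $k$-way expansion
constant are
\[
\phi(A)=\frac{\partial A}{\mu(A)},\qquad
\rho_k=\min_{A_1,\dots,A_k\ \text{disjoint}}\ \max_i\phi(A_i),
\]
with the convention $\rho_0=0$. The discrete form \cite{Dod}, \cite{AM}
of Cheeger's inequality \cite{Che} reads $\rho_2\le\sqrt{2\lambda_2}$.
Miclo \cite{Mic08} conjectured that $\Lambda_k$ and $\lambda_k$ are
comparable up to a factor depending only on $k$, and this was confirmed
in \cite{LGT}.

\begin{theorem}[Lee--Oveis Gharan--Trevisan]\label{lgt}
For the normalized Laplacian of a graph and $k\ge2$,
\[
\Lambda_k\le Ck^6\lambda_k,\qquad
\rho_k\le Ck^2\sqrt{\lambda_k},\qquad
\rho_k\le C\sqrt{\lambda_{2k}\log k}.
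\]
\end{theorem}

\par\noindent\textbf{Remark.}
A bound of the third type was found independently by Louis, Raghavendra,
Tetali and Vempala \cite{LRTV}, and noisy hypercubes show that the factor
$\sqrt{\log k}$ is needed. Extensions to Markov operators and manifolds
are due to Miclo \cite{Mic15} and Funano \cite{Fun}; see also \cite{Liu}.
The third bound is empty when $\lambda_{2k}$ is much larger than
$\lambda_k$. The problem left open in \cite{LGT} is to find the true
dependence on $k$ when the same index appears on both sides.

\medskip
A related problem is the eigengap heuristic of spectral clustering,
according to which a large ratio $\lambda_{k+1}/\lambda_k$ should signal
$k$ clusters. The rigorous versions known to us require the ratio to grow
with $k$. This is so in Davies's work on metastable states \cite{Dav} and
in \cite{OGT}. In \cite{LGT}, a ratio of order $\log^2k$ between
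eigenvalues with proportional indices yields a fixed fraction of $k$
sets of conductance $O(\sqrt{\lambda_k})$.

We settle both problems. All constants below are absolute, and no attempt
is made to optimize them.

\begin{theorem}\label{main-graph}
There is a constant $C_3$ such that, for every graph and
$0\le j<k\le|V|$,
\begin{equation}\label{increment}
\rho_k\le\rho_j+C_3\sqrt{\lambda_k\,\big(1+\log(k-j)\big)}.
\end{equation}
In particular, $\rho_k\le C_3\sqrt{\lambda_k(1+\log k)}$.
\end{theorem}

The logarithm thus measures only the number of sets still missing. The
sum rule allows us to bound that number spectrally.

\begin{theorem}\label{main}
There is a constant $C_*$ such that, for every symmetric Markov generator
and every $k$,
\begin{equation}\label{main-ineq}
\Lambda_k\le C_*\,\lambda_k\,
\log\Big(2+\min\big\{k,\ N_k(C_*\lambda_k)\big\}\Big).
\end{equation}
In particular, $\Lambda_k\le C_*\lambda_k\log(k+2)$ always, and
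$\Lambda_k\le C_*\lambda_k$ whenever $\lambda_{k+1}>C_*\lambda_k$.
\end{theorem}

Section \ref{sec-graphs} is combinatorial and contains the proof of
Theorem \ref{main-graph}. In Section \ref{sec-riesz} we bring in the sum
rule, prove Theorem \ref{main}, and derive its corollaries. The last
section shows that \eqref{main-ineq} is optimal up to the constant and
proposes a conjecture. Theorem \ref{lgt} is not used in any proof.

\section{The Construction of Disjoint Sets in Graphs}\label{sec-graphs}

In this section a graph is fixed. We choose sets one at a time, keeping
track of the low-energy functions that the chosen sets do not yet account
for. Arguments that either split an old set or add a new one appear in
\cite{Tan} and \cite{OGT}. The difficulty is to prevent the losses from
accumulating.

Two elementary bounds will be used:
\begin{equation}\label{elem}
\E(f)\le2\|f\|^2,\qquad \E\Big(\sum f_i\Big)\le2\sum\E(f_i).
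\end{equation}
The second is for functions with disjoint supports, and holds because an
edge meets at most two supports. We also recall the computation behind
Cheeger's inequality. For $A_t=\{f^2>t\}$ we have
$\int_0^\infty\mu(A_t)\,dt=\|f\|^2$ and, by Cauchy--Schwarz,
\begin{equation}\label{level}
\int_0^\infty\partial A_t\,dt
=\frac12\sum_{x,y}w(x,y)\,|f(x)^2-f(y)^2|\le\sqrt{2\E(f)}\,\|f\|.
\end{equation}
Therefore $\rho_k\le\sqrt{2\Lambda_k}$. If $u\perp1$ is an eigenfunction
for $\lambda_2$, then $\E(u_\pm)\le\lambda_2\|u_\pm\|^2$, and so
$\rho_2\le\sqrt{2\lambda_2}$.

A nonempty set $S\subset V$ is itself a graph, with the restrictions of
$\mu$ and $w$. We call this the \emph{induced graph}, denote its form by
$\E_S$, and put $\partial_SA=w(A,S\setminus A)$ for $A\subset S$. For
disjoint sets $S_i$ we have $\sum_i\E_{S_i}(f)\le\E(f)$.

\subsection{Boundary estimates from tightness}

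Call a nonempty set $S$ \emph{tight} if $\phi(A)\ge\phi(S)$ for all
nonempty $A\subset S$. Minimizing $\phi$ over subsets, a step familiar
from flow-based cut improvement \cite{LR}, shows that every nonempty set
contains a tight set of no larger conductance.

\begin{lemma}\label{tight}
a) If $S$ is tight and $A\subset S$, then
$\partial A\le\phi(S)\mu(A)+2\partial_SA$.

b) If $U$ is a union of disjoint tight sets of conductance at most
$\theta$, then for every $A\subset V$,
\[
\partial(A\setminus U)\le\partial A+\theta\,\mu(A\cap U).
\]
\end{lemma}

\pf
For $A\subset S$, tightness gives
\[
\partial S-w(A,V\setminus S)+\partial_SA=\partial(S\setminus A)
\ge\phi(S)\big(\mu(S)-\mu(A)\big).
\]
In other words,
\begin{equation}\label{trace}
w(A,V\setminus S)\le\phi(S)\mu(A)+\partial_SA .
\end{equation}
Adding $\partial_SA$ proves a). For b), apply \eqref{trace} to the
intersection of $A$ with each of the tight sets and sum, obtaining
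\[
w(A\cap U,A\setminus U)\le\theta\mu(A\cap U)+w(A\cap U,V\setminus A).
\]
Now add $w(A\setminus U,V\setminus A)$ to both sides.
\done

\subsection{A linear bound from Cheeger's inequality}

The next lemma will be needed only for $k$ below an absolute constant.

\begin{lemma}\label{linear}
For every graph, $\rho_k\le4k\sqrt{\lambda_k}$.
\end{lemma}

\pf
Let $\eta>\lambda_k$. As $\rho_1=0$, it suffices to prove
$\rho_{r+1}\le\rho_r+4\sqrt\eta$ for $1\le r<k$. Take disjoint tight sets
$S_1,\dots,S_r$ of conductance at most $\theta=\rho_r$, with union $U$.

Suppose that some $\E_{S_i}$ has a second eigenvalue at most $2\eta$.
Then $S_i$ contains two disjoint sets with
$\partial_{S_i}A\le2\sqrt\eta\,\mu(A)$. By Lemma \ref{tight}a) their
conductances are at most $\theta+4\sqrt\eta$, and we replace $S_i$ by
them.

Otherwise, choose a unit vector $f$ in the span of the first $k$
eigenfunctions that is orthogonal to $1_{S_1},\dots,1_{S_r}$. Then
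$2\eta\|f1_U\|^2\le\sum_i\E_{S_i}(f)\le\eta$. By \eqref{level} and
Lemma \ref{tight}b), the sets $A_t=\{f^2>t\}$ satisfy
\[
\int_0^\infty\mu(A_t\setminus U)\,dt\ge\frac12,\qquad
\int_0^\infty\partial(A_t\setminus U)\,dt\le\sqrt{2\eta}+\frac\theta2 .
\]
Some $A_t\setminus U$ is therefore nonempty with conductance at most
$\theta+2\sqrt{2\eta}$, and we add it to the family.
\done

\subsection{One set from many functions}

Let $Y$ be a space of functions with orthonormal basis $f_1,\dots,f_m$,
$m\ge1$. Following \cite{LGT}, put $F=(f_1,\dots,f_m):V\to\rz^m$ and
$\hF=F/|F|$, with $\hF$ an arbitrary unit vector where $F=0$. Define a
measure on $V$ by
\[
\sigma_Y(x)=\mu(x)|F(x)|^2 .
\]
It has total mass $m$, does not depend on the basis, and decreases when
$Y$ is replaced by a subspace. We write $\sigma$ when $Y$ is understood.
For a unit vector $v$ we have $\sum_x\mu(x)(F(x)\cdot v)^2=1$, whence
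\begin{equation}\label{cap}
\sigma\{x:\hF(x)\cdot v\ge1/2\}\le4 .
\end{equation}
Expanding the squares also gives
\begin{equation}\label{polar}
|F(x)|\,|F(y)|\,|\hF(x)-\hF(y)|^2\le|F(x)-F(y)|^2 .
\end{equation}
We call $Y$ \emph{concentrated} if
\[
\sum_{x,y:\ \hF(x)\cdot\hF(y)\ge3/4}\sigma(x)\sigma(y)\ge\frac m{16},
\]
and \emph{diffuse} otherwise. Set $C_1=1100$.

\begin{lemma}\label{extract}
Let $\eta>0$, and let $U$ be a union of disjoint tight sets of
conductance at most $\theta$. Let $Y$ have dimension $m\geq 1$, with
$\E(f)\le\eta\|f\|^2$ on $Y$ and $\sigma_Y(U)\le m/512$. Assume one of
the following:
\begin{itemize}
\item[(i)] $\theta\ge C_1\sqrt{\eta(1+\log m)}$;
\item[(ii)] $\theta\ge C_1\sqrt\eta$, and $Y$ is concentrated.
\end{itemize}
Then there is a tight set $S\subset V\setminus U$ with $\phi(S)\le\theta$
and $\sigma_Y(S)\le1280$.
\end{lemma}

\pf
We first construct a finite measure $\PP$ on subsets $B\subset V$ and a
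number $\ell$ such that, for all $x,y\in V$,
\begin{gather}
\PP(x\in B)\le1,\qquad
\PP(x\in B,\ y\notin B)\le\ell\,|\hF(x)-\hF(y)|,\label{P1}\\
\int1_B(x)\,\sigma(B)\,d\PP\le5,\qquad
\int\sigma(B)\,d\PP\ge\frac m{64},\label{P2}\\
\theta>128\,(2+\ell)\sqrt{2\eta}.\label{P3}
\end{gather}

In case (ii), choose a center $c\in V$ with weight $\sigma(c)$ and
$\tau\in(1/2,3/4)$ with Lebesgue measure, and let
$B=\{x:\hF(x)\cdot\hF(c)>\tau\}$. By \eqref{cap}, the centers for which
$B$ can contain a given $x$ have total weight at most $4$. This gives
\eqref{P1} with $\ell=4$. The first part of \eqref{P2} holds because
$\sigma(B)\le4$, and the second because $Y$ is concentrated. Finally,
\eqref{P3} holds since $768\sqrt2<C_1$.

In case (i) we use Gaussian caps, as in \cite{CMM}, \cite{LGT},
\cite{LRTV}. Let $\xi$ be a standard Gaussian vector, let $Q(a)$ be the
probability that a standard normal variable exceeds $a$, and put
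\[
a=\sqrt{6(1+\log m)},\qquad B=\{x:\xi\cdot\hF(x)>a\}.
\]
Let $\PP$ be the law of $B$ divided by $Q(a)$. Then $\PP(x\in B)=1$ and
$\int\sigma(B)\,d\PP=m$.

Let $v,v'$ be unit vectors at an angle $\alpha\le\frac\pi2|v-v'|$, and
use polar coordinates in a plane containing them (adding a coordinate if
$m=1$). The event $\xi\cdot v>a\ge\xi\cdot v'$ requires the radius to
exceed $a$, and for each radius it confines the angle to a set of measure
at most $\alpha$. Its probability is thus at most
\[
\frac{\alpha}{2\pi}e^{-a^2/2}\le a\,Q(a)\,|v-v'|,
\]
where we used $Q(a)\ge(2\pi)^{-1/2}e^{-a^2/2}a/(1+a^2)$ and $a>2$. Hence
\eqref{P1} holds with $\ell=a$, and \eqref{P3} follows from
$2+a\le2a$ and $256\sqrt{12}<C_1$.

If $v\cdot v'<1/2$, then $|v+v'|^2\le3$. The probability that both
$\xi\cdot v$ and $\xi\cdot v'$ exceed $a$ is then at most
\[
Q(2a/\sqrt3)\le e^{-a^2/6}Q(a)\le Q(a)/m ,
\]
the first inequality coming from the substitution
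$t\mapsto\sqrt{t^2+a^2/3}$ in the integral defining $Q$. Together with
\eqref{cap} this bounds the first integral in \eqref{P2} by $4+1$.

With $\PP$ in hand, let $A=\{x\in B:|F(x)|^2>t\}$, and integrate with
respect to $d\PP\,dt$ over $t>0$. From \eqref{P1} and \eqref{P2},
\[
\iint\mu(A)\ge\frac m{64},\qquad
\iint\mu(A)\sigma(B)\le5m,\qquad
\iint\mu(A\cap U)\le\frac m{512}.
\]
By \eqref{P1} and \eqref{polar}, the event $x\in A$, $y\notin A$ has
measure at most
\begin{multline*}
\big(|F(x)|^2-|F(y)|^2\big)_+
+\ell\min\{|F(x)|^2,|F(y)|^2\}\,|\hF(x)-\hF(y)|\\
\le(2+\ell)\,|F(x)|\,|F(x)-F(y)| .
\end{multline*}
Sum against $w(x,y)$. Since $\sum w(x,y)|F(x)|^2\le m$ and
$\sum w(x,y)|F(x)-F(y)|^2\le2\eta m$, the Cauchy--Schwarz inequality and
\eqref{P3} yield
\[
\iint\partial A\le(2+\ell)\sqrt{2\eta}\,m<\frac{\theta m}{128}.
\]
Because $\frac1{64}=\frac5{1280}+\frac2{512}+\frac1{128}$, the quantity
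\[
\mu(A)\Big(1-\frac{\sigma(B)}{1280}\Big)-2\mu(A\cap U)
-\frac{\partial A}\theta
\]
has a positive integral, and so it is positive for some $B$ and $t$.
For this choice $\sigma(B)<1280$, and by Lemma \ref{tight}b),
\[
\theta\mu(A\setminus U)>\theta\mu(A\cap U)+\partial A
\ge\partial(A\setminus U).
\]
Take for $S$ a subset of $A\setminus U$ of least conductance.
\done

\subsection{Many sets from one}

Given $\eta>0$, the \emph{low modes} of a set $S$ are the eigenfunctions
of $\E_S$ with eigenvalue at most $2^{10}\eta$, extended by zero. Let
$n(S)\ge1$ be the dimension of their span. If $f$ is orthogonal to them,
then
\begin{equation}\label{poincare}
2^{10}\eta\,\|f1_S\|^2\le\E_S(f).
\end{equation}
Put $M=1280\cdot2^{10}$ and $C_2=256M$.

\begin{theorem}\label{alt}
Let $\eta>0$ and $\theta\ge C_1\sqrt\eta$. Let $\mathcal S_0$ be a
possibly empty family of disjoint tight sets of conductance at most
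$\theta$. Let $Y_0$ be a space of dimension $p\ge1$, orthogonal to the low
modes of all members of $\mathcal S_0$, on which $\E(f)\le\eta\|f\|^2$.

Then there are disjoint sets $A_1,\dots,A_s$, $s\ge0$, meeting no member
of $\mathcal S_0$, with $\phi(A_i)\le\theta+C_2\sqrt\eta$, for which one
of the following holds.

a) $s\ge p$.

b) $s<p$ and $\theta<C_1\sqrt{\eta(1+\log p)}$. Moreover, there are a set
$U\supset\bigcup A_i$ and a diffuse space $Y\subset Y_0$ of dimension
$m\ge p-s$ with $\sigma_Y(U)\le m/512$.
\end{theorem}

\pf
We choose disjoint tight sets $S_1,S_2,\dots$ of conductance at most
$\theta$, outside the members of $\mathcal S_0$. Call $S_i$ \emph{rich}
if $n(S_i)\ge M$, and put $s_i=\min\{n(S_i),M\}$. By Lemma \ref{linear}
in the induced graph, $S_i$ contains $s_i$ disjoint sets with
$\partial_{S_i}A\le128M\sqrt\eta\,\mu(A)$. By Lemma \ref{tight}a) these
have conductance at most $\theta+C_2\sqrt\eta$. They will be the sets
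$A_1,\dots,A_s$.

Suppose that $S_1,\dots,S_r$ have been chosen, $r\ge0$. Let $Y_r$ consist
of the functions in $Y_0$ orthogonal to the low modes of those $S_i$ that
are not rich. We maintain the property
\begin{equation}\label{light}
\sigma_{Y_r}(S_i)\le1280,\qquad 1\le i\le r.
\end{equation}
Put $s=s_1+\dots+s_r$. If $s\ge p$, we stop with a).

Otherwise, let $b$ be the number of rich sets. The space $Y_r$ is cut out
of $Y_0$ by $s-Mb$ linear conditions, so
\[
m:=\dim Y_r\ge p-s+Mb .
\]
Thus $m\ge p-s\ge1$ and $b\le m/M$. Let $U$ be the union of
$S_1,\dots,S_r$ and the members of $\mathcal S_0$. Sum \eqref{poincare}
over the members of $\mathcal S_0$ and the $S_i$ that are not rich, and
over an orthonormal basis of $Y_r$. This shows that these sets together
have $\sigma_{Y_r}$-mass at most $2^{-10}m$. For the rich sets we use
\eqref{light}. Hence
\[
\sigma_{Y_r}(U)\le2^{-10}m+1280\,b\le m/512 .
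\]
If neither (i) nor (ii) of Lemma \ref{extract} holds for $Y=Y_r$, we stop
with b), because $m\le p$. If one of them holds, that lemma supplies
$S_{r+1}$, and \eqref{light} persists because $Y_{r+1}\subset Y_r$. Each
step increases $s$, so the process ends.
\done

\par\noindent\textbf{Remark.}
A set may have many low modes, and resolving all of them would be
expensive. The bound \eqref{light} makes this unnecessary: a rich set
provides $M$ sets while absorbing a much smaller amount of mass. Each
$S_i$ is therefore split only once, into boundedly many parts.

\subsection{The logarithmic bound from the alternative}

We now prove Theorem \ref{main-graph}. Fix $\eta>\lambda_k$, to be sent
to $\lambda_k$ at the end, and let $Y^{(k)}$ be the span of the first $k$
eigenfunctions.

Apply Theorem \ref{alt} with $\mathcal S_0=\emptyset$, $Y_0=Y^{(k)}$ and
$\theta=C_1\sqrt{\eta(1+\log k)}$. Case b) is excluded, and so every
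graph satisfies
\begin{equation}\label{jzero}
\rho_k\le(C_1+C_2)\sqrt{\lambda_k(1+\log k)} .
\end{equation}
This is the case $j=0$.

For $j\ge1$ put $d=k-j$, and take disjoint tight sets $S_1,\dots,S_j$ of
conductance at most $\rho_j$. Choose integers $1\le s_i\le n(S_i)$ whose
sum is $\min\{k,\sum_in(S_i)\}$. Then $s_i\le d+1$, so
$1+\log s_i\le2(1+\log d)$. By \eqref{jzero} in the induced graph and
Lemma \ref{tight}a), $S_i$ contains $s_i$ disjoint sets of conductance at
most
\[
\rho_j+2(C_1+C_2)\sqrt{2^{11}\eta(1+\log d)} .
\]
If $\sum_in(S_i)\ge k$, we have found $k$ sets. If not,
$p=k-\sum_in(S_i)$ lies between $1$ and $d$, and $Y^{(k)}$ has a subspace
$Y_0$ of dimension $p$ orthogonal to the low modes of all the $S_i$.
Apply Theorem \ref{alt} with $\mathcal S_0=\{S_1,\dots,S_j\}$ and
\[
\theta=\rho_j+C_1\sqrt{\eta(1+\log d)}.
\]
Case b) is again excluded, and we obtain the $p$ missing sets. This proves
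\eqref{increment} with $C_3=100(C_1+C_2)$.
\done

\section{Lower Bounds for Riesz Means and Upper Bounds for $\Lambda_k$}
\label{sec-riesz}

We turn to case b) of Theorem \ref{alt}. A diffuse space will be shown
to force additional eigenvalues, with the following consequence. Put
$c_0=(40C_2)^{-2}$.

\begin{theorem}\label{almost}
Suppose that a graph satisfies $\lambda_k\le c_0$ and $N_k(1/5)\le d$,
where $0\le d\le k$ is an integer. Then $\rho_{k-d}\le1/20$.
\end{theorem}

The gap theorem of \cite{LGT} also rests on the principle that a
spread-out embedding produces extra eigenvalues. We obtain these
eigenvalues by the method of \cite[Section 3]{HH}, which avoids any loss
depending on the dimension of the embedding. For real functions $f$ and
$G$ on a graph, expanding the square gives
\begin{equation}\label{bethe}
\E(e^{iG}f)-\E(f)
=\sum_{x,y}w(x,y)f(x)f(y)\big(1-\cos(G(x)-G(y))\big).
\end{equation}
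This is the discrete Bethe sum rule. If $f=u_j$ is a normalized
eigenfunction, the left side equals
$\sum_l(\lambda_l-\lambda_j)|\langle u_l,e^{iG}u_j\rangle|^2$.

\begin{lemma}\label{riesz}
Let $Y$ be a diffuse space of dimension $m$ on which
$\E(f)\le\eta\|f\|^2$, with $\eta\le1/400$, and let
$\sigma_Y(U)\le m/512$. Let $H$ be the operator of the form $\E$
restricted to functions vanishing on $U$. Then, for $z=1/10$, its Riesz
mean of order two satisfies
\[
R_2(z):=\Tr(z-H)_+^2\ge2mz^2 .
\]
In particular, $H$ has at least $2m$ eigenvalues below $1/10$.
\end{lemma}

\pf
Let $\xi$ be a centered Gaussian vector in $\rz^m$ with covariance $6I$,
so that $\mathbb E\,e^{i\xi\cdot v}=e^{-3|v|^2}$. Consider the functions
$h_{\alpha,\xi}=e^{i\xi\cdot\hF}f_\alpha$, $1\le\alpha\le m$. By
\eqref{bethe} and \eqref{polar},
\begin{align*}
\mathbb E\sum_\alpha\E(h_{\alpha,\xi})
&\le\eta m+3\sum_{x,y}w(x,y)|F(x)||F(y)|\,|\hF(x)-\hF(y)|^2\\
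&\le7\eta m .
\end{align*}
With $W=V\setminus U$, define the nonnegative operator
\[
\gamma=\mathbb E\sum_\alpha
|1_Wh_{\alpha,\xi}\rangle\langle1_Wh_{\alpha,\xi}| .
\]
Its trace is $m-\sigma(U)$. The triangle inequality and \eqref{elem} give
$\E(1_Wh)\le2\E(h)+4\|1_Uh\|^2$, so $\Tr\gamma H\le14\eta m+4\sigma(U)$.
Consequently
\begin{equation}\label{lower}
\Tr\gamma(z-H)\ge
\Big(\frac{511}{5120}-\frac{14}{400}-\frac4{512}\Big)m\ge\frac{zm}2 .
\end{equation}

On $W\times W$ the kernel of $\gamma$ is
$F(x)\cdot F(y)\,e^{-3|\hF(x)-\hF(y)|^2}$, and hence
\[
\Tr\gamma^2\le\sum_{x,y}\mu(x)\mu(y)\big(F(x)\cdot F(y)\big)^2
e^{-6|\hF(x)-\hF(y)|^2}.
\]
The pairs with $\hF(x)\cdot\hF(y)\ge3/4$ contribute less than $m/16$,
because $Y$ is diffuse. For the other pairs the exponential is at most
$e^{-3}<1/16$, and by orthonormality the sum without the exponential
equals $m$. Thus $\Tr\gamma^2\le m/8$. By \eqref{lower} and
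Cauchy--Schwarz,
\[
\frac{z^2m^2}4\le\big(\Tr\gamma(z-H)_+\big)^2\le\frac m8\,R_2(z).
\]
The last assertion follows because $H\ge0$, so that each eigenvalue
contributes at most $z^2$ to $R_2(z)$.
\done

\par\noindent\textbf{Proof of Theorem \ref{almost}.}
Apply Theorem \ref{alt} with $\eta=c_0$, $\theta=1/40$,
$\mathcal S_0=\emptyset$, and $Y_0$ the span of the first $k$
eigenfunctions. We get $s$ disjoint sets of conductance at most $1/20$.
In case a) there is nothing more to prove.

In case b), Lemma \ref{riesz} provides a space of dimension $2m$ of
functions vanishing on $U$, with Rayleigh quotients at most $1/10$. Add to
it the indicators of $A_1,\dots,A_s\subset U$. By \eqref{elem}, the
Rayleigh quotient on the resulting space is at most $1/5$. Hence
$\lambda_{s+2m}\le1/5$. Since $s+2m\ge k+(k-s)$, we find that
$k-s\le N_k(1/5)\le d$, that is, $s\ge k-d$.
\done

We pass to a general Markov generator by means of the heat semigroup.
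For $z>0$ put
\[
\E_z(f)=\langle f,(1-e^{-L/z})f\rangle,\qquad
\phi_z(A)=\frac{\E_z(1_A)}{\mu(A)} .
\]
The bounded form $\E_z$ decreases as $z$ increases, and $\E_z\le\E/z$.

\begin{lemma}\label{heat}
If there are $k$ disjoint sets of positive measure with
$\phi_z(A_i)\le1/10$, then $\Lambda_k\le z$.
\end{lemma}

\pf
Let $T=e^{-L/z}$ and $g_i=(T1_{A_i}-\frac12)_+$. These functions have
disjoint supports because $\sum_iT1_{A_i}\le1$. The form of a Markov
generator does not increase under normal contractions
\cite[Section 1.4]{FOT}, and $xe^{-2x}\le1-e^{-x}$ for $x\ge0$. Therefore
\[
\E(g_i)\le\E(T1_{A_i})\le z\,\E_z(1_{A_i})\le\frac z{10}\mu(A_i).
\]
On the other hand,
\[
\int_{A_i}g_i\,d\mu\ge\langle1_{A_i},T1_{A_i}\rangle-\tfrac12\mu(A_i)
\ge\tfrac25\mu(A_i),
\]
so that $\|g_i\|^2\ge\frac4{25}\mu(A_i)$. The Rayleigh quotient of $g_i$
is at most $5z/8$.
\done

\par\noindent\textbf{Proof of Theorem \ref{main}.}
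We discretize as in \cite{Mic15}. A finite partition $V$ of $X$ into sets
of positive measure becomes a graph $G_z$ with the measure $\mu$ and the
weights $w(a,b)=\langle1_a,e^{-L/z}1_b\rangle$. Its form is the
restriction of $\E_z$ to the functions constant on each cell, and its
conductance is $\phi_z$.

Suppose that $\lambda_k>0$. Put $C_*=\max\{4/c_0,\,1600C_3^2\}$ and
\[
d=\min\{k,N_k(C_*\lambda_k)\},\qquad z_0=\frac{2\lambda_k}{c_0},\qquad
z_1=C_*\lambda_k\log(2+d).
\]
Then $z_0\le z_1$ and $z_0\le C_*\lambda_k$. Take a space of dimension
$k$ on which $\E(f)\le\frac32\lambda_k\|f\|^2$, and approximate a basis of
it by simple functions. Since $\E_z$ is bounded and $\E_z\le\E/z$, we
obtain a single partition for which
\[
\lambda_k(G_z)\le2\lambda_k/z\qquad\text{for }z=z_0\text{ and }z=z_1 .
\]

We claim that $\rho_{k-d}(G_{z_0})\le1/20$. This is trivial if $d=k$, so
let $d=N_k(C_*\lambda_k)<k$. On the spectral subspace of $L$ for
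$(z_0,\infty)$ we have $\E_{z_0}(f)\ge(1-e^{-1})\|f\|^2$. Hence
$\lambda_j(G_{z_0})\le1/5$ implies that the spectral subspace for
$[0,z_0]$ has dimension at least $j$, and so $\lambda_j\le z_0$. The graph
$G_{z_0}$ therefore satisfies $N_k(1/5)\le d$, as well as
$\lambda_k(G_{z_0})\le c_0$. The claim follows from Theorem \ref{almost}.

As $\phi_{z_1}\le\phi_{z_0}$, we also have $\rho_{k-d}(G_{z_1})\le1/20$.
If $d\ge1$, then $1+\log d\le2\log(2+d)$, and Theorem \ref{main-graph}
gives
\[
\rho_k(G_{z_1})\le\frac1{20}
+C_3\sqrt{\frac{4\lambda_k\log(2+d)}{z_1}}\le\frac1{10}.
\]
For $d=0$ this bound is already contained in the claim. By Lemma
\ref{heat}, $\Lambda_k\le z_1$, which is \eqref{main-ineq}.

Finally, suppose that $\lambda_k=0$. For any $z>0$ the partition can be
chosen to make $\lambda_k(G_z)$ arbitrarily small. Then \eqref{jzero} and
Lemma \ref{heat} give $\Lambda_k\le z$, so $\Lambda_k=0$.
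\done

The first corollary is the eigengap heuristic, with constants independent
of $k$ and with the error measured in operator norm.

\begin{corollary}\label{cor-gap}
Suppose that $0<C_*\lambda_k<\lambda_{k+1}<\infty$, and let $\Pi$ be the
projection onto the first $k$ eigenfunctions. There are disjointly
supported functions $g_1,\dots,g_k\ge0$, with Rayleigh quotients at most
$C_*\lambda_k$, such that the projection $\Pi'$ onto their span satisfies
\[
\|\Pi-\Pi'\|^2\le2C_*\,\frac{\lambda_k}{\lambda_{k+1}} .
\]
\end{corollary}

\pf
The functions exist by \eqref{main-ineq}, since $\log2<1$. For a unit
vector $f$ in their span, \eqref{span} gives
$\lambda_{k+1}\|(1-\Pi)f\|^2\le\E(f)\le2C_*\lambda_k$. For orthogonal
projections of equal finite rank, $\|\Pi-\Pi'\|=\|(1-\Pi)\Pi'\|$.
\done

On a compact weighted Riemannian manifold, with Neumann conditions if
there is a boundary, define $\rho_k$ as for graphs, with an infimum and
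with $\partial A$ the weighted perimeter of $A$ in the interior.

\begin{corollary}
On every graph and every compact weighted manifold,
\[
\rho_k^2\le4C_*\lambda_k
\log\Big(2+\min\{k,N_k(C_*\lambda_k)\}\Big).
\]
\end{corollary}

\pf
On a graph, $\rho_k^2\le2\Lambda_k$ by \eqref{level}. On a manifold, the
coarea formula replaces the right side of \eqref{level} by
$2\sqrt{\E(f)}\,\|f\|$, so that $\rho_k^2\le4\Lambda_k$.
\done

The counting function may be traded for the tail of the partition
function.

\begin{corollary}
There is a constant $C$ such that, if $\lambda_k>0$,
\[
\Lambda_k\le C\lambda_k
\log\Big(2+\sum_{j>k}e^{-\lambda_j/\lambda_k}\Big).
\]
\end{corollary}

\pf
Use $N_k(C_*\lambda_k)\le e^{C_*}\sum_{j>k}e^{-\lambda_j/\lambda_k}$ in
\eqref{main-ineq}.
\done

We also obtain a bound for Schr\"odinger operators that is uniform in the
dimension, the domain and the potential. Here $\lambda_k$ and $\Lambda_k$
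are defined by the form of the operator.

\begin{corollary}\label{cor-schr}
Let $H=-\Delta+q$ on a connected open set $\Omega\subset\rz^n$, with
Dirichlet conditions, where $q$ is locally integrable and bounded below.
If $H$ has compact resolvent, then
\[
\Lambda_k-\lambda_1\le C_*(\lambda_k-\lambda_1)\log(k+2).
\]
\end{corollary}

\pf
The ground state $u_1$ is positive almost everywhere, and
$u_1^{-1}(H-\lambda_1)u_1$ is a symmetric Markov generator on
$L^2(\Omega,u_1^2\,dx)$. Multiplication by $u_1$ preserves signs and
supports, so Theorem \ref{main} applies.
\done

\section{Remarks on Sharpness and a Conjecture}

The noisy hypercubes of \cite{LGT}, \cite{LRTV} show that the factor
$\sqrt{1+\log k}$ in Theorem \ref{main-graph} has the right order. A
Gaussian example does the same for Theorem \ref{main}, including its
dependence on $N_k$.

Let $1\le n<k$, and let $X$ be the disjoint union of $\rz^n$, with the
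standard Gaussian measure $\mu_n$, and $k-n-1$ atoms. Let $L$ be
$-\Delta+x\cdot\nabla$ on $\rz^n$ and zero on the atoms. The eigenvalues
$0$ and $1$ have multiplicities $k-n$ and $n$, so $\lambda_k=1$. Counting
Hermite polynomials gives
\[
n\le N_k(C_*)\le(n+1)^{C_*}.
\]
Among $k$ disjointly supported functions, at least $n+1$ vanish on all
the atoms. One of these, say $g$, has $\mu_n\{g\ne0\}\le1/(n+1)$.
Normalize it by $\|g\|=1$. Jensen's inequality and the logarithmic
Sobolev inequality of Gross \cite{Gro} give
\[
\log(n+1)\le\int g^2\log g^2\,d\mu_n\le2\int|\nabla g|^2\,d\mu_n .
\]
Thus $\Lambda_k\ge\frac12\lambda_k\log(n+1)$. The two sides of
\eqref{main-ineq} are therefore comparable, uniformly in $1\le n<k$.

In this example only the eigenvalues comparable to $\lambda_k$ matter.
This suggests that, in general, each lower eigenvalue should be weighted
by the logarithm of its distance in index from $k$.

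\begin{conjecture}\label{conj}
There is a constant $C$ such that, for every graph,
\[
\rho_k\le C\max_{1\le j\le k}
\sqrt{\lambda_j\big(1+\log(k+1-j)\big)} .
\]
\end{conjecture}

We have not proved this, but Theorem \ref{main-graph} gives it up to a
factor of order $\log\log(k+2)+1$. To see this, put $d_0=0$ and
$d_{i+1}=\min\{k,(d_i+1)^2\}$. As long as $d_i<k$, \eqref{increment}
yields
\[
\rho_{k-d_i}-\rho_{k-d_{i+1}}
\le C_3\sqrt{2\lambda_{k-d_i}\big(1+\log(d_i+1)\big)},
\]
and the sequence reaches $k$ after $O(\log\log(k+2)+1)$ steps. Removing
this factor would mean replacing the sum over scales by its largest term.

\begin{thebibliography}{LRTV}

\bibitem[AM]{AM} N. Alon and V. D. Milman, \emph{$\lambda_1$,
isoperimetric inequalities for graphs, and superconcentrators},
J. Combin. Theory Ser. B \textbf{38} (1985), 73--88.

\bibitem[Che]{Che} J. Cheeger, \emph{A lower bound for the smallest
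eigenvalue of the Laplacian}, in Problems in Analysis, Princeton Univ.
Press, 1970, 195--199.

\bibitem[CMM]{CMM} E. Chlamtac, K. Makarychev and Y. Makarychev,
\emph{How to play unique games using embeddings}, Proc. FOCS 2006,
687--696.

\bibitem[Dav]{Dav} E. B. Davies, \emph{Metastable states of symmetric
Markov semigroups II}, J. London Math. Soc. (2) \textbf{26} (1982),
541--556.

\bibitem[Dod]{Dod} J. Dodziuk, \emph{Difference equations, isoperimetric
inequality and transience of certain random walks}, Trans. Amer. Math.
Soc. \textbf{284} (1984), 787--794.

\bibitem[FOT]{FOT} M. Fukushima, Y. Oshima and M. Takeda,
\emph{Dirichlet Forms and Symmetric Markov Processes}, 2nd ed.,
de Gruyter, 2011.

\bibitem[Fun]{Fun} K. Funano, \emph{Eigenvalues of Laplacian and
multi-way isoperimetric constants on weighted Riemannian manifolds},
arXiv:1307.3919.

\bibitem[Gro]{Gro} L. Gross, \emph{Logarithmic Sobolev inequalities},
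Amer. J. Math. \textbf{97} (1975), 1061--1083.

\bibitem[HH]{HH} E. M. Harrell II and L. Hermi, \emph{On Riesz means of
eigenvalues}, Comm. Partial Differential Equations \textbf{36} (2011),
1521--1543.

\bibitem[HS]{HS} E. M. Harrell II and J. Stubbe, \emph{On trace
identities and universal eigenvalue estimates for some partial
differential operators}, Trans. Amer. Math. Soc. \textbf{349} (1997),
1797--1809.

\bibitem[HHT]{HHT} B. Helffer, T. Hoffmann-Ostenhof and S. Terracini,
\emph{Nodal domains and spectral minimal partitions}, Ann. Inst.
H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 101--138.

\bibitem[LR]{LR} K. Lang and S. Rao, \emph{A flow-based method for
improving the expansion or conductance of graph cuts}, Proc. IPCO 2004,
325--337.

\bibitem[Lap]{Lap} A. Laptev, \emph{Dirichlet and Neumann eigenvalue
problems on domains in Euclidean spaces}, J. Funct. Anal. \textbf{151}
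(1997), 531--545.

\bibitem[LGT]{LGT} J. R. Lee, S. Oveis Gharan and L. Trevisan,
\emph{Multiway spectral partitioning and higher-order Cheeger
inequalities}, J. ACM \textbf{61} (2014), Art. 37.

\bibitem[Liu]{Liu} S. Liu, \emph{An optimal dimension-free upper bound
for eigenvalue ratios}, arXiv:1405.2213.

\bibitem[LRTV]{LRTV} A. Louis, P. Raghavendra, P. Tetali and S. Vempala,
\emph{Many sparse cuts via higher eigenvalues}, Proc. STOC 2012,
1131--1140.

\bibitem[M1]{Mic08} L. Miclo, \emph{On eigenfunctions of Markov processes
on trees}, Probab. Theory Related Fields \textbf{142} (2008), 561--594.

\bibitem[M2]{Mic15} L. Miclo, \emph{On hyperboundedness and the spectrum
of Markov operators}, Invent. Math. \textbf{200} (2015), 311--343.

\bibitem[OGT]{OGT} S. Oveis Gharan and L. Trevisan, \emph{Partitioning
into expanders}, Proc. SODA 2014, 1256--1266.

\bibitem[Tan]{Tan} M. Tanaka, \emph{Multi-way expansion constants and
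partitions of a graph}, arXiv:1112.3434.

\end{thebibliography}

\end{document}
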